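\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\title{The final state of the Yang--Mills field on the Schwarzschild manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\Dir}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Lb}{\underline L}
\newcommand{\la}{\lessapprox}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sD}{D^{S}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\maketitle

\begin{abstract}
We describe the late-time behaviour of Yang--Mills fields outside a Schwarzschild black hole. The gauge group is any compact Lie group, and the solution is any smooth solution of finite energy. There is no assumption of smallness, symmetry, vanishing charge or weighted decay. We prove that every sequence of times tending to infinity has a subsequence along which the field converges locally, modulo gauge, to a smooth stationary solution. The curvature converges weakly in $L^2_{\rm loc}$, and strongly away from the photon sphere. In particular, every time-periodic solution of finite energy is stationary.

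The proof shows that a limit, which at first has only finite energy, is smooth, that it is analytic in the angular variables, and that it is then determined by time-independent data on the event horizon.
\end{abstract}

\section{Introduction}

This paper concerns the behaviour at late times of Yang--Mills fields outside a black hole. Fix a compact Lie group $G$ and an invariant inner product on its Lie algebra. A connection $A$ on a principal $G$-bundle has a covariant derivative $D$ and a curvature $F$. The Yang--Mills equations are
\begin{equation}\label{eYM}
D^aF_{ab}=0,\qquad D_{[a}F_{bc]}=0 .
\end{equation}
We pose them on the fixed background
\[
ds^2=-(1-2M/r)\,dt^2+(1-2M/r)^{-1}dr^2+r^2g_{S^2},\qquad r>2M .
\]
For $G=U(1)$ they are the Maxwell equations. Smooth data satisfying the constraint give smooth global solutions \cite{EM,CS}. If $\vec E$ and $\vec B$ are the fields measured by static observers, the conserved energy is
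\[
E=\frac12\int_{t={\rm const}}(|\vec E|^2+|\vec B|^2)\,r^2\,dr\,d\omega .
\]

A basic expectation in relativity is that a field outside a black hole settles down, however large it is at first. Part of it falls in, part escapes, and what remains is stationary. For the Maxwell field the stationary solutions are the Coulomb fields, and Blue \cite{Blue} proved that everything else decays. We prove a form of this expectation for the full nonlinear equations.

We call $A$ \emph{stationary} if $i_{\p_t}F=D\Phi$ for a smooth section $\Phi$ of the adjoint bundle. In a gauge with $A_t=-\Phi$, this says that $\p_tA=0$. We say that $A_n\to A_\infty$ \emph{modulo gauge} if there are a locally finite cover of the exterior by balls, and trivializations of the bundles over each ball, in which the potentials converge weakly in $H^1$ and the transition functions converge locally uniformly.

\begin{theorem}[Final state]\label{tMain}
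Let $A$ be a smooth solution of \eqref{eYM} on $\{t\ge0,\ r>2M\}$ with energy $E<\infty$. Let $t_n\to\infty$ and $A_n=A(t_n+\cdot)$. There are a subsequence and a smooth solution $A_\infty$ on the whole exterior with the following properties.
\begin{enumerate}
\item $A_n\to A_\infty$ modulo gauge. In the same trivializations, $F_n\to F_\infty$ strongly in $L^2_{\rm loc}(\{r\ne3M\})$.
\item $A_\infty$ is stationary, with $\Phi\to0$ as $r\to2M$.
\item $A_\infty$ has energy at most $E$. The components of $F_\infty$ in a stationary null frame which is regular at the future event horizon are $O(r^{-2})$, uniformly for $r>2M$.
\end{enumerate}
\end{theorem}

\begin{corollary}[No breathers]\label{cPeriodic}
A smooth solution of finite energy which is periodic in $t$, up to a gauge transformation, is stationary.
\end{corollary}

The main advance is that the data are arbitrary. ``Stationary'' cannot be replaced by ``Coulomb'', since already for $G=SU(2)$ there are infinitely many other static solutions \cite{BRZ,HH}. We do not prove that the limit is independent of the subsequence, and we obtain no rate. Nor do we exclude that some energy, at frequencies tending to infinity, concentrates exactly on the photon sphere $r=3M$.

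Because of the static solutions, which are unstable, there is no local decay estimate for $F$ and no background about which to linearize. We study the possible limits instead. Multipliers of red-shift and $r^p$ type \cite{DR1,DR2} show that a limit carries no radiation at either end of the exterior. In particular, its energy at radius $r\sim R$ is $O(1/R)$, which is the scale-invariant bound. This gives weak limits with uniform local bounds in the gauges of Uhlenbeck \cite{Uh}.

The main step is to show that such a limit is smooth. We apply a radial multiplier, as in \cite{BS,DR1}, to each dyadic frequency. The resulting estimate degenerates at the photon sphere and controls only $(1-3M/r)F$ and the radial derivative of $F$. We show that the cubic error can be arranged so that two of its three factors are of this controlled kind. A null structure, of the type found by Klainerman and Machedon \cite{KM}, then gains a small power of the frequency, and the gain can be iterated. For smooth solutions the same degenerate norm gives an estimate with no loss of derivatives, and this yields analyticity in the angular variables. Finally, we construct $\Phi$ by integrating outwards from the horizon, and a uniqueness argument in a scale of analytic norms shows that $i_{\p_t}F=D\Phi$.

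We now describe earlier work. For the Maxwell field, the results of \cite{Blue} were extended and sharpened in \cite{ST,AB,MTT}, among other papers. The nonlinear stability of subextremal Kerr black holes has recently been established \cite{Hintz,Szeftel}; those results concern small perturbations. For large Yang--Mills fields, local decay in Minkowski space goes back to \cite{GS}. On the Schwarzschild manifold, the asymptotic results we know of concern the spherically symmetric, purely magnetic $SU(2)$ ansatz, in which \eqref{eYM} becomes one scalar equation in $1+1$ dimensions. Bizo\'n, Rostworowski and Zengino\u glu \cite{BRZ} studied large solutions numerically and argued that a solution which does not disperse must approach a static one. Ghanem and H\"afner \cite{GH} proved decay for small energy, and H\"afner and Huneau \cite{HH} proved the instability of the nontrivial static solutions.

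Several ideas come from other settings. That limiting trajectories of a dissipative equation can be analytic is due to Hale and Raugel \cite{HR}. Joly and Laurent combined this with unique continuation for damped semilinear waves, including some cases with trapping \cite{JL1,JL2}; see also \cite{LL}. A different lossless estimate at the photon sphere appears in \cite{HK}. Extending a symmetry off the horizon follows Hawking's rigidity argument \cite{HE,AIK}. Summing Strichartz estimates over short time intervals follows \cite{BC}.

Section \ref{sNotation} fixes the notation. In section \ref{sEnergies} we prove the energy estimates and construct the limit. We prove that it is smooth in section \ref{sSmooth}, analytic in the angles in section \ref{sAnalytic}, and stationary in section \ref{sStationary}. Appendix \ref{sTrilinear} contains the null form estimate.

\section{Notation}\label{sNotation}

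\subsection{Coordinates and field equations}

Take $M=1$. Let $x$ be the Regge--Wheeler coordinate, with $dr/dx=1-2/r$ and $x=0$ at $r=3$. Put
\[
\varpi=1-2/r,\qquad V=\varpi/r^2,\qquad k=1-3/r,\qquad \kappa=-V'/(2V)=k/r,
\]
and $L=\p_t+\p_x$, $\Lb=\p_t-\p_x$. The equations are conformally invariant, so from now on we use the optical metric and its volume form,
\[
\mathbf g=-dt^2+dx^2+V^{-1}g_{S^2},\qquad dv=V^{-1}dt\,dx\,d\omega .
\]
The vector $\p_t$ is parallel, and we measure tensors with the parallel, positive definite metric $\mathbf g+2dt^2$. The $j$th derivative of the Riemann tensor is $O(r^{-2-j})$. We use frames $e_0=\p_t$, $e_1=\p_x$, and $e_2,e_3$ equal to $V^{1/2}$ times an orthonormal frame of $S^2$. They are parallel along $\p_t$ and $\p_x$, and $\nabla_{e_B}\p_x=\kappa e_B$ for $B=2,3$.

On differential forms, let $c(\xi)=\xi\wedge{}+i_{\xi^\sharp}$ and $\gamma^a=-c(e^0)c(e^a)$. Then $\gamma^0=1$, and $\gamma^1,\gamma^2,\gamma^3$ are symmetric, anticommute, and have square $1$. Define
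\[
\Dir=\gamma^aD_a,\qquad \cN(a)u=\gamma^b[a_b,u]\quad\text{for a $1$-form $a$}.
\]
Equations \eqref{eYM} are equivalent to $\Dir F=0$. In a local gauge $\Dir=\Dir_0+\cN(A)$, where $\Dir_0=\gamma^a\nabla_a$, and $\cN(A)$ is pointwise skew-symmetric. With $\Box=D^aD_a$,
\begin{equation}\label{eSquare}
(2D_t-\Dir)\Dir=-\Box+(\text{multiplication by curvature}).
\end{equation}

\subsection{Norms and Lie derivatives}

The \emph{box} centred at $(t_0,x_0)$ is $\{|t-t_0|\le r_0/4,\ |x-x_0|\le r_0/4\}\times S^2$, where $r_0=r(x_0)$.

Let $0<q<1$, and let $K$ be a large constant depending on $q$. Let $\varrho(x)$ be smooth and non-decreasing, with $\varrho=1$ for $x\le1$ and $\varrho=x$ for $x\ge2$. For $t_0\in\R$ and $R\ge1$ put
\[
h=\frac{R^{1/2}\varrho^2}{R^2+\varrho^2+(t-t_0)^2/K^2},\qquad
w=\varpi^{-q}r^{-1/2}h,\qquad f=h\int_0^x\varpi^{-q}r^{-1/2}\,dx .
\]
Since $h_x\ge0$, with $h_x=0$ for $x\le1$, and $|h_t|\le h/(K\varrho)$, we have
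\begin{equation}\label{eWeights}
f_x\ge w,\qquad \kappa f\sim k^2w,\qquad |f|\lesssim r|k|w,\qquad |f_t|\lesssim K^{-1}|k|w,\qquad |\p_{t,x}^jf|\lesssim r^{1-j}w,
\end{equation}
uniformly in $t_0$ and $R$. The weight $w$ varies by a bounded factor on each box. On a given box, $w\sim\varpi^{-q}$ for a suitable choice of $t_0$ and $R$. Define
\[
\|u\|_{(q)}^2=\sup_{t_0,R}\int w|u|^2\,dv .
\]

Let $\Omega_1,\Omega_2,\Omega_3$ be the rotations, so that $|\Omega_i|+r|\nabla\Omega_i|\lesssim r\varpi^{-1/2}$. Let $\Lie_i$ be the Lie derivative along $\Omega_i$, made gauge covariant by using $D$. For a word $I$, let $\Lie^I$ be the corresponding product. Then $[\Lie_i,D_Y]={\rm ad}\,F(\Omega_i,Y)$ when $[\Omega_i,Y]=0$, and
\begin{equation}\label{eCommute}
\Dir\Lie_iu=\Lie_i\Dir u-\cN(i_{\Omega_i}F)u .
\end{equation}
After lemma \ref{lLate}, constants may depend on $E$, $G$ and $q$.

\section{Control of energies}\label{sEnergies}

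\subsection{The energy at late times}

For a $2$-form $u$, the energy-momentum tensor $T[u]_{ab}=\ip{u_{ac}}{u_b{}^c}-\frac14\mathbf g_{ab}\ip{u_{cd}}{u^{cd}}$ is trace-free, and its divergence is $O(|u||\Dir u|)$. Let $e_+$, $e_-$ and $e_*$ be the integrals of $\frac12T(L,L)$, $\frac12T(\Lb,\Lb)$ and $\frac12T(L,\Lb)$ against $V^{-1}d\omega$. They are non-negative, and $e=\frac12(e_++e_-)+e_*$ is the energy per unit $x$. For $u=F$, the divergence identity says $\Lb e_++VL(e_*/V)=0$ and $Le_-+V\Lb(e_*/V)=0$. Hence, for any function $p(t,x)$,
\begin{align}
\Lb(pe_+)+L(pe_*)&=(\Lb p)\,e_++V^{-1}L(Vp)\,e_*,\label{ePlus}\\
L(pe_-)+\Lb(pe_*)&=(Lp)\,e_-+V^{-1}\Lb(Vp)\,e_* .\label{eMinus}
\end{align}

\begin{lemma}\label{lLate}
For $0<q<1$ and every $x_0$, the solution in theorem \ref{tMain} satisfies
\[
\limsup_{t_0\to\infty}\int_{{\rm box}(t_0,x_0)}|F|^2\,dv\le C_qE\,\varpi(x_0)^q .
\]
\end{lemma}

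\begin{proof}
For bounded $x_0$ this follows from conservation of energy. Fix a large $x_1$, and let $\chi$ increase from $0$ to $1$ on $[x_1,x_1+1]$. All the multipliers below are bounded, so that finiteness of the energy justifies integrating \eqref{ePlus} and \eqref{eMinus}.

\emph{The components $e_+,e_*$ for $x_0\gg x_1$.} Let $R=r_0$, and use \eqref{ePlus} with
\[
p=\chi(x)\min(V^{-1}H,\,C_1R^{1/2}),\qquad H=(R+r+|t-t_0|/10)^{-3/2},
\]
where $C_1$ is so large that the minimum is $V^{-1}H$ on the box. For $x\ge x_1$,
\[
\Lb\log(V^{-1}H)\le-2\kappa+1.65/r\le-1/(4r),\qquad L\log H\le-(R+r+|t-t_0|/10)^{-1}.
\]
Where the minimum is the constant, we use $V'<0$. Thus, apart from the terms with $\chi'$, the right side of \eqref{ePlus} is non-positive, and on the box it is at most $-cR^{-1/2}(e_++e_*)$. The terms with $\chi'$ have integral $O(ER^{-1/2})$. Integrate over $t\ge0$. The term at $t=0$ tends to zero as $t_0\to\infty$, by dominated convergence. This gives the bound for $e_++e_*$.

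\emph{The components $e_-,e_*$ for $x_0\ll-x_1$.} Use \eqref{eMinus} with $p=\chi(-x)\min(V^{-q}H,C_1V(x_0)^{-q})$ and $H=(1+|t-t_0|/K)^{-2}$. Now $L\log(V^{-q}H)=2q\kappa+O(1/K)$ and $\Lb\log(V^{1-q}H)=2(1-q)\kappa+O(1/K)$ are both at most $-c$. The same argument gives the bound $CEV(x_0)^q$.

\emph{The component $e_-$ for $x_0\gg x_1$.} For $t>t_*$ put $\Gamma_{t_*}=\min(|x|/(t-t_*),1/10)^{3/2}$. Since $\kappa x\to1$, we have $L\Gamma_{t_*}\ge0$ and $\Lb(V\Gamma_{t_*})\ge0$ for $x\ge x_1$. Let $\chi_0$ increase from $0$ to $1$ on $[x_0/4,x_0/2]$. By \eqref{eMinus}, the bounded function
\[
\mathcal M(t)=\int\chi_0\Gamma_0\,(e_-+e_*)\,dx
\]
satisfies $\mathcal M'\ge-C_{x_0}t^{-3/2}$. It therefore has a limit.

Let $t_*=t_0-100x_0$. For $t\ge t_*$, let $p=\chi_0\Gamma_{t_*}$ where $x<t-t_*$, and $p=\chi_0\Gamma_0$ elsewhere. The jump of $p$ contributes non-negatively to the right side of \eqref{eMinus}. We have $p=\chi_0\Gamma_0$ at $t=t_*$, and $p-\chi_0\Gamma_0\to0$ uniformly as $t\to\infty$. On the box, $Lp\gtrsim1/R$. By the bound already proved for $e_*$, the term with $\chi_0'$ is $O(ER^{-1}\sum_jj^{-3/2})$ once $t_0$ is large. Hence
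\[
R^{-1}\int_{\rm box}e_-\lesssim\mathcal M(\infty)-\mathcal M(t_*)+ER^{-1},
\]
and $\mathcal M(\infty)-\mathcal M(t_*)\to0$.

\emph{The component $e_+$ for $x_0\ll-x_1$.} Here $\Lb\Gamma_{t_*}\ge0$ and $L(V\Gamma_{t_*})\ge0$. Repeat the last argument with \eqref{ePlus}, with $|x|$ in place of $x$, and with $\chi_0$ decreasing from $1$ to $0$ on $[x_0+1,x_0+2]$. This gives the bound $CE|x_0|^2V(x_0)^q$, which suffices because $q<1$ is arbitrary.
\end{proof}

\subsection{The effect of trapping}

Let $u$ be a section of a Euclidean vector bundle with a metric connection $D$ whose curvature is $O(r^{-2})$. Let $\psi(x)\ge0$ be non-decreasing, and constant for $x\le1$. For a small constant $c_0>0$ put
\begin{gather*}
X=\psi f\p_x,\qquad y=\tfrac12{\rm div}X-c_0\kappa\psi f,\\
J_a[u]=\ip{D_au}{D_Xu}-\tfrac12X_a\ip{D^bu}{D_bu}+y\ip u{D_au}-\tfrac12(\p_ay)|u|^2 .
\end{gather*}

\begin{lemma}[Trapping lemma]\label{lTrap}
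With $\tilde\psi=\sum_{j\le3}|r^j\psi^{(j)}|$,
\[
{\rm div}J[u]\ge\ip{\Box u}{D_Xu+yu}+c\,\psi w\left(|D_xu|^2+k^2|Du|^2\right)-C\tilde\psi wr^{-2}|u|^2 .
\]
\end{lemma}

\begin{proof}
The difference ${\rm div}J-\ip{\Box u}{D_Xu+yu}$ equals
\begin{multline*}
((\psi f)_x-c_0\kappa\psi f)|D_xu|^2+(1-c_0)\kappa\psi f\sum_{B=2,3}|D_Bu|^2+c_0\kappa\psi f|D_tu|^2\\
-\psi f_t\ip{D_tu}{D_xu}-\tfrac12(\Box y)|u|^2+X^b\ip{D^au}{[D_a,D_b]u}.
\end{multline*}
Use \eqref{eWeights}, choosing first $c_0$ small and then $K$ large. The last term is $O(\psi w|k||Du||u|/r)$.
\end{proof}

\subsection{Construction of the limit}\label{ssLimit}

Pass to a subsequence along which $|F_n|^2dv$ converges weakly to a measure $\mathfrak m$. We sum lemma \ref{lLate}, with an exponent larger than $q$, over boxes. At a dyadic radius $r\gtrsim1$ the boxes contribute $O((r/R)^{1/2})$ if $r\le R$, and $O((R/r)^{1/2})$ if $r\ge R$. Near the horizon the sum is geometric. Thus
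\begin{equation}\label{eMeasure}
\sup_{t_0,R}\int w\,d\mathfrak m<\infty\qquad\text{for every }0<q<1 .
\end{equation}

Cover the exterior by coordinate balls $Q$, called \emph{cells}, whose radius $\ell_Q$ is a power of $2$ comparable to $\epsilon_0r$. The coordinates $z$ are $t$, $x$ and normal coordinates on $S^2$, translated and rescaled so that $Q$ is the unit ball $B_1\subset\R^4$. The metric $\ell_Q^{-2}\mathbf g$ is then uniformly smooth and close to the Minkowski metric. We require that the balls $B_{1/4}$ cover and that the balls $B_4$ have bounded overlap. Let $\eta_Q$ be a uniformly smooth partition of unity supported in the balls $B_{1/2}$, and let $w_Q$ be the value of $w$ at the centre of $Q$. Norms in a cell refer to the rescaled metric. We write $\|\cdot\|_{p,p'}$ for the norm of $L^p$ in time with values in $L^{p'}$ in space, and $\|\cdot\|_2=\|\cdot\|_{2,2}$.

The $L^2$ norm of $F$ in four dimensions is scale invariant. So the local energy inequality, applied in a box and in $B_4$, gives
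\begin{equation}\label{eSlice}
\limsup_n\|F_n\|_{\infty,2}^2\lesssim\min\big(\epsilon_0E,\ \mathfrak m(\overline{B_4})\big)\quad\text{on }B_1 .
\end{equation}
Uhlenbeck's theorem \cite{Uh} states that a smooth connection on $B_1$ with $\|F\|_2$ sufficiently small has a gauge in which $A\in W^{1,3}$, $\sum_j\p_jA_j=0$ and $\|A\|_{H^1}\lesssim\|F\|_2$. We fix $\epsilon_0$ small and put $A_n$ in this gauge, for all large $n$ depending on $Q$. With $\Delta$ the Laplacian of $\R^4$,
\begin{equation}\label{eCoulomb}
\Delta A_l=\sum_j\p_j\left(F_{jl}-[A_j,A_l]\right).
\end{equation}

For $\chi\in C_c^\infty(B_1)$, it follows that $|\chi A|\lesssim|z|^{-3}*(|F|+|A|+|A||\chi A|)$, with the factors restricted to $B_1$. Here $F$ and $A$ are bounded in $L^\infty L^2$, and by Young's inequality they contribute a bounded term in $L^\infty L^5$. Since $|z|^{-3}\le|z^0|^{-3/4}|\vec z\,|^{-9/4}$, the Hardy--Littlewood--Sobolev inequality bounds the last term in $L^6L^5$ by $C\|A\|_{L^4}\|\chi A\|_{6,5}$, which is absorbed. So $A^2$ is locally bounded in $L^3L^{5/2}$, and Young's inequality once more gives
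\begin{equation}\label{eLfive}
\|\chi A_n\|_{\infty,5}\lesssim1 .
\end{equation}

The transition functions satisfy $dg=gA-A'g$, so they are locally bounded in $W^{1,5}$, which embeds compactly in $C^0$. After a diagonal argument, in each cell $A_n$ converges weakly in $H^1$ and strongly in $L^4_{\rm loc}$, and the transition functions converge locally uniformly. The limit is a weak solution of \eqref{eYM} which satisfies \eqref{eSlice}--\eqref{eLfive}. \emph{From now on, $A$ and $F$ denote this limit.}

\section{Smoothness of the limit}\label{sSmooth}

\subsection{Waves in a cell}

Fix $q$. In a cell we write $t,x$ for the rescaled coordinates and identify tensors with their frame components. We extend the metric outside $B_2$ so that it is static, and flat outside a compact set in space. On $B_2$,
\begin{equation}\label{eDx}
[\Dir_0,\p_x]=O(k)\p+O(1).
\end{equation}
Let $P_\mu$, $\mu=1,2,4,\dots$, be Littlewood--Paley projections in the space-time frequency $\zeta=(\tau,\xi)$, and write $u_\mu=P_\mu(\chi u)$. Estimates are asserted for every cutoff $\chi\in C_c^\infty(B_1)$, uniformly for bounded families with a common support. The cutoffs on the right of an estimate may be larger than those on the left. We discard the $O(\mu^{-\infty})$ tails produced by cutoffs and smooth coefficients. We write $X\la Y$ if $X\le C_\epsilon\Lambda^\epsilon Y$ for every $\epsilon>0$, where $\Lambda$ is the largest frequency involved.

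For $\beta\ge0$ put $s=\max(0,\beta-\frac12)$ and $b=\beta-s\in[0,\frac12]$. We shall prove the following statement for all $\beta$.

\medskip\noindent
$\mathbf H(\beta)$: \emph{For each cutoff there are numbers $n_Q$, with $\sup_{t_0,R}\sum_Qw_Qn_Q^2<\infty$, such that in each cell}
\[
\|(kF)_\mu\|_{\infty,2}+\mu^{-1}\|\p_xF_\mu\|_{\infty,2}\le n_Q\mu^{-\beta},\qquad \|P_{\ge\mu}(\chi F)\|_{\infty,2}\le n_Q\mu^{-s}.
\]

By \eqref{eMeasure} and \eqref{eSlice}, $\mathbf H(0)$ holds. The numbers $n_Q$ are uniformly bounded. We write $n$ for the sum of $n_{Q'}$ over the cells $Q'$ which meet $Q$.

We use the Strichartz estimates for smooth metrics \cite{MSS}. For $p>2$ and $1/p+1/p'=1/2$, on a unit time interval, a scalar function satisfies
\[
\|\langle\nabla\rangle^{-2/p}u\|_{p,p'}\lesssim\|u(0)\|_{L^2}+\|\p_tu(0)\|_{H^{-1}}+\|\Box u\|_{L^1H^{-1}} .
\]
By \eqref{eSquare} and the energy estimate, this applies to the components of a solution of $\Dir_0v=0$. Now suppose that $v$, $h_1$, $h_2$ have frequency $\lesssim\mu$ and $\Dir_0v=h_1+h_2$. Let $p\downarrow2$, and use duality, the Christ--Kiselev lemma \cite{CK} and Bernstein's inequality. For an interval $I$ with $|I|\le1$ and any $t_1\in I$, we get
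\[
\|v\|_{L^\infty(I)L^2}+\mu^{-1}\|v\|_{L^2(I)L^\infty}\la\|v(t_1)\|_{L^2}+|I|^{1/2}\left(\|h_1\|_{L^2(I)L^2}+\mu\|h_2\|_{\infty,1}\right).
\]
Put $c_1=\|v\|_{\infty,2}+\mu\|h_2\|_{\infty,1}$ and $c_2=c_1+\|h_1\|_2$. Square-summing over intervals of length $c_1/c_2$ gives the first estimate below. Averaging in $t_1$ and optimizing $|I|$ gives the second:
\begin{equation}\label{eStr}
\|v\|_{2,\infty}\la\mu\,(c_1c_2)^{1/2},\qquad \|v\|_{\infty,2}\la(\|v\|_2\,c_2)^{1/2}.
\end{equation}

We call $v$ a \emph{wave} of frequency $\mu$ and size $c$ if it has frequency $\lesssim\mu$ and
\[
\|v\|_{\infty,2}\la c,\qquad \|h_1\|_2\la c,\qquad \|h_2\|_{\infty,1}\la c/\mu,\qquad \|h_2\|_2\la\mu^{1/3}c .
\]
It is \emph{pure} if $h_2=0$. By \eqref{eStr}, a wave satisfies $\|v\|_{2,\infty}\la\mu c$. Both classes are preserved by smooth scalar factors, by scalar Fourier multipliers of order zero, and by translations through $O(1/\mu)$. If $v$ is pure and the multiplier $\Pi$ is supported where $|\zeta|\sim\mu$, away from the light cone, then by ellipticity
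\begin{equation}\label{eOffCone}
\|\Pi v\|_2\la c/\mu .
\end{equation}

\begin{lemma}\label{lWaves}
Assume $\mathbf H(\beta)$.
\begin{enumerate}
\item[(a)] $F_\mu$ is a pure wave of size $n\mu^{-s}$. The potential and the transition functions satisfy
\[
\|A_\mu\|_{\infty,2}\la\mu^{-1-s},\quad\|A_\mu\|_{2,\infty}\la\mu^{-s},\quad\|g_\mu\|_{\infty,2}\la\mu^{-2-s},\quad\|g_\mu\|_{2,\infty}\la\mu^{-1}.
\]
\item[(b)] $A_\mu=\sum_ji_{\p_j}(\Delta^{-1}\p_jF_\mu)+R_\mu$, where the first term is omitted if $\mu=1$, and
\[
\|R_\mu\|_{1,\infty}\la\mu^{-1-s},\qquad\|R_\mu\|_{2,\infty}+\mu\|R_\mu\|_{\infty,2}\la\mu^{-1/2-s}.
\]
The same bounds hold for $\mu^{-1}\p R_\mu$.
\item[(c)] $\mu^{-1}\p_xF_\mu$ is a wave of size $n\mu^{-\beta}$. Also, $(kF)_\mu$ is the sum of a pure wave of size $n\mu^{-\beta}$ and a term $r_\mu$ with $\|r_\mu\|_{\infty,2}+\mu^{-1}\|r_\mu\|_{2,\infty}\la n\mu^{-1-s}$.
\end{enumerate}
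\end{lemma}

\begin{proof}
(a) Write $u\in Z^a$ if $\|u_\mu\|_{\infty,2}\la\mu^{-a}$. The paraproduct decomposition and Bernstein's inequality in the three space variables give $Z^aZ^{a'}\subset Z^{\min(a,a',a+a'-3/2)}$ for $a+a'>0$. By \eqref{eCoulomb} and \eqref{eLfive}, $A\in Z^1$. If $A\in Z^a$ with $a\ge1$, then $A^2\in Z^{a-1/2}$, so $A\in Z^{\min(1+s,a+1/2)}$. Hence $A\in Z^{1+s}$ and $A^2\in Z^{1/2+s}$. In the same way, $dg=gA-A'g$ gives $g\in Z^{2+s}$.

Suppose that $\|A_\mu\|_{2,\infty}\la\mu^a$, as is true for $a=1/2$. Split $A$ at frequency $\mu^{3/2}$, and use Bernstein's inequality from $L^1$ to $L^2$ on the product with the high part. This gives $\|P_\mu(\cN(A)\chi F)\|_2\la n\mu^{3a/2}$. Then \eqref{eStr} gives $\|F_\mu\|_{2,\infty}\la n\mu^{1+3a/4}$, and \eqref{eCoulomb} gives $\|A_\mu\|_{2,\infty}\la\mu^{3a/4}$. Iterating, $\|A_\mu\|_{2,\infty}\la1$ and $\|F_\mu\|_{2,\infty}\la n\mu$.

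Now $P_\mu(\cN(A)\chi F)$ consists of terms $A_{\le\mu^2}F_{\gtrsim\mu}$, $A_{>\mu^2}F_{\gtrsim\mu}$ and $A_{\sim\mu}F_{\ll\mu}$. Their $L^2$ norms are $\la n\mu^{-s}$, $\mu^{3/2}\mu^{-2}n\mu^{-s}$ and $\mu^{-1-s}n\mu$. So $F_\mu$ is a pure wave of size $n\mu^{-s}$, and \eqref{eCoulomb} gives $\|A_\mu\|_{2,\infty}\la\mu^{-s}$. The last bound for $g$ follows from its equation, by splitting the potentials at frequency $\mu^2$.

(b) By (a), $\|(A^2)_\mu\|_2\la\mu^{-1-s}$, so $\|(A^2)_\mu\|_{2,\infty}\la\mu^{1/2-s}$. Also $\|(A^2)_\mu\|_{1,\infty}\la\mu^{-s}$; here two factors of frequency $\nu>\mu^2$ contribute $\la\mu^3\nu^{-2-2s}$. Now use \eqref{eCoulomb}. Commutators with the cutoff and the frame are terms like $\mu^{-1}A_{\sim\mu}$ and $\mu^{-2}F_{\sim\mu}$, which obey the stated bounds.

(c) If $\beta=0$, this follows from (a). Let $\beta>0$ and $\mu\gg1$, and call a term \emph{good} if its $L^2$ norm is $\la n\mu^{-\beta}$. Any term of size $n\mu^{-1-s}$ is good. Let $\Pi$ cut off to $|\tau|\gtrsim\mu$, and put $Y=\p_t^{-1}\Pi F_\mu$ and $r_\mu=\frac12k_x\gamma^1Y$. The Clifford relations give
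\[
\Dir_0(\gamma^1Y)=2\gamma^1\p_tY+2\p_xY-\gamma^1\Dir_0Y+O(Y).
\]
By \eqref{eOffCone} and $\mathbf H(\beta)$, it follows that $\Dir_0r_\mu=k_x\gamma^1F_\mu+\text{good}$. This cancels the commutator of $\Dir_0$ with $k$. Using \eqref{eDx} as well, and leaving the cutoffs implicit,
\begin{align*}
\Dir_0((kF)_\mu-r_\mu)&=-P_\mu(\cN(A)kF)+\text{good},\\
\Dir_0(\mu^{-1}\p_xF_\mu)&=-\mu^{-1}P_\mu\big(\cN(A)\p_xF+\cN(\p_xA)F\big)+\text{good}.
\end{align*}

Suppose that $(kF)_\mu$ and $\mu^{-1}\p_xF_\mu$ are $\la n\mu^{1-\beta+a}$ in $L^2L^\infty$ for all $\mu$. This is true for $a=b$. By (b), $\|\p_xA_\mu\|_{2,\infty}\la\mu^{1-\beta+a}$ and $\|\p_xA_\mu\|_{\infty,2}\la\mu^{-\beta}$. In the first equation, $A_{\sim\mu}(kF)_{\ll\mu}$ is $\la\mu^{-1-s}n(1+\mu^{1-\beta+a})$ in $L^2$, and the other products are good, as in (a). In the second, the products $A_{\lesssim\mu}\p_xF_{\sim\mu}$, $A_{\sim\mu}\p_xF_{\ll\mu}$, $\p_xA_{\lesssim\mu}F_{\sim\mu}$ and $\p_xA_{\sim\mu}F_{\ll\mu}$ have $L^2$ norms
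\[
\la n\mu^{1-\beta},\qquad n\mu^{-s}(1+\mu^{1-\beta}),\qquad n\mu^{-s}(1+\mu^{1-\beta+a}),\qquad n\mu^{1-\beta}.
\]
Let $h_2$ collect the remaining products in the second equation, in which both frequencies are $\sim\nu\gg\mu$. Then $\|h_2\|_{\infty,1}\la\mu^{-1}\sum_\nu n\nu^{-s-\beta}\la n\mu^{-1-\beta}$. In both equations $\|h_1\|_2\la n\mu^{-\beta+a}$. By \eqref{eStr} we may replace $a$ by $a/2$, and so, after iterating, by $0$.

It remains to bound $\|h_2\|_2$. If $b\le1/3$, let $\p_x$ act on the whole product; as in (a), $\|h_2\|_2\la n\mu^{-s}\le n\mu^{1/3-\beta}$. If $b>1/3$, frequency $\nu$ contributes
\[
\la n\mu^{-\beta}\min\big((\nu/\mu)^{1-\beta},\ \mu^{1/2}(\mu/\nu)^\beta\big),
\]
by the $L^2L^\infty$ bounds and by Bernstein's inequality respectively. Splitting the sum at $\nu=\mu^{3/2}$ gives $n\mu^{1/3-\beta}$.
\end{proof}

\subsection{The cubic term}

The null structure enters through the next lemma, which is proved in appendix \ref{sTrilinear}. Put $\delta=1/42$.

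\begin{lemma}\label{lTrilinear}
Let $v_1,v_2,v_3$ be waves of sizes $c_1,c_2,c_3$, at least one of them pure, with $v_1$ a $2$-form. Let $\Lambda_0$ and $\Lambda$ be the smallest and largest of their frequencies, and let $Y$ be a smooth vector field supported in $B_2$. Then
\[
\Big|\int\ip{\cN(i_Yv_1)v_2}{v_3}\,dz\Big|\la\min(\Lambda_0,\Lambda^{1-\delta})\,c_1c_2c_3 .
\]
\end{lemma}

Since $b\le1/2$, we have
\begin{equation}\label{eInterp}
\min(\Lambda_0,\Lambda^{1-\delta})\le\Lambda_0^b\Lambda^{1-b-\delta/2}.
\end{equation}
The bound with the right side of \eqref{eInterp} remains true when $v_2$ is $(kF)_\nu$, counted as having size $n\nu^{-\beta}$. Indeed, by H\"older's inequality the term $r_\nu$ gives the factor $\Lambda_0\nu^{b-1}\le\Lambda_0^b$.

\begin{lemma}\label{lCubic}
Assume $\mathbf H(\beta)$. Let $P$ be a real, even multiplier of order zero supported where $|\zeta|\sim\mu$. Put $\cK_0=\mu^{-2}P^2\p_t$ and $\cK=\p_x\cK_0$. Let $m$ be $k$ times a cutoff, and let $U=\chi F$. Then
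\[
\Big|\int\ip{\cN(A)U}{(m\cK+\cK m)U}\,dz\Big|\la n^2\mu^{-2\beta-\delta/2}.
\]
\end{lemma}

\begin{proof}
Decompose $A$ into its pieces $A_\nu$, and use lemma \ref{lWaves}(b) for each.

\emph{The case $\nu\gtrsim\mu$.} Write the integrand as
\[
2\ip{\cN(A_\nu)mU}{\cK U}+\ip{\cN(A_\nu)U}{[\cK,m]U}.
\]
Only frequencies $\nu'\lesssim\nu$ of the middle factor contribute. The main part of $A_\nu$ comes from pure waves of size $\nu^{-1-s}$. The factor $\cK U$ is a wave of size $n\mu^{-\beta}$, and $[\cK,m]U$ is a wave of size $n\mu^{-1-s}$. By lemma \ref{lTrilinear} and \eqref{eInterp}, the two integrals are
\[
\la\nu'^{\,b}\nu^{1-b-\delta/2}\,\nu^{-1-s}\,n\nu'^{-\beta}\,n\mu^{-\beta}\le n^2\nu^{-\beta-\delta/2}\mu^{-\beta}
\quad\text{and}\quad\la\nu^{1-\delta}\,\nu^{-1-s}\,n^2\mu^{-1-s}.
\]
The remainder $R_\nu$, placed in $L^1L^\infty$, contributes $\la n^2\nu^{-1-s}\mu^{-\beta}$. Since $2\beta\le2s+1$, these bounds sum to the one required.

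\emph{The case $\nu\ll\mu$.} Now both factors $U$ have frequency $\sim\mu$. The operator $\cK$ is symmetric, and $\cN(A_\nu)$ is skew and commutes with $m$. So the integral is
\[
\int\ip{[\cK,\cN(A_\nu)]mU}{U}=\int\ip{\cN(\p_xA_\nu)\cK_0mU}{U}-\int\ip{[\cK_0,\cN(A_\nu)]mU}{\p_xU}.
\]
In the first term, $\p_xA_\nu$ comes from waves of size $\nu^{-\beta}$, up to a remainder which is $\la1$ in $L^1L^\infty$. The term is therefore
\[
\la\big(\nu^b\mu^{1-b-\delta/2}\nu^{-\beta}+1\big)\,n\mu^{-1-\beta}\,n\mu^{-s}\lesssim n^2\mu^{-2\beta-\delta/2}.
\]
For the second, write $\cK_0$ as a convolution and apply the fundamental theorem of calculus. The commutator is then $\mu^{-2}$ times an average of expressions $\cN(\p A_\nu(\cdot+z_1))(mU)(\cdot+z_2)$, with a weight which decays rapidly in $\mu(|z_1|+|z_2|)$. Here $\p A_\nu$ comes from pure waves of size $1$, with the same kind of remainder. So this term is $\la\mu^{-2}\mu^{1-\delta/2}\,n\mu^{-\beta}\,n\mu^{1-\beta}$. There are $O(\log\mu)$ values of $\nu$.
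\end{proof}

\subsection{Gain of regularity}

\begin{lemma}\label{lInduction}
$\mathbf H(\beta)$ implies $\mathbf H(\beta+\delta/10)$.
\end{lemma}

\begin{proof}
Let $T_\lambda$, $\lambda\in2^{\mathbb Z}$, be Littlewood--Paley projections in the \emph{unscaled} time variable. They are the same operators in every cell. In a cell where $\mu=\lambda\ell_Q$ is large, let $S$ be a smooth cutoff to $|\xi|\le C\mu$, and put
\[
P=T_\lambda S,\qquad U=\chi F,\qquad u_Q=\mu^{-1}PU,\qquad \mathsf e=n\mu^{-1-s}.
\]
Here $\chi=1$ on a ball as close to $B_1$ as we wish. In unscaled terms, $u_Q$ is the $2$-form $\lambda^{-1}PU$. The functions $\p_xu_Q$ and $k\nabla u_Q$ are good, in the sense used above. The functions $u_Q$ and $\Dir_0u_Q$ are $\la\mathsf e$ in $L^2$. Note that $\mathsf e\cdot n\mu^{-\beta}\le n^2\mu^{-2\beta-1/2}$. By \eqref{eOffCone},
\begin{equation}\label{eRemoveS}
\|T_\lambda(1-S)U\|_2+\|[\Dir_0,P]U\|_2\la\mathsf e,
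\end{equation}
because $\Dir_0$ commutes with $T_\lambda$, and the symbol of $[\Dir_0,S]$ is supported where $|\xi|\sim C\mu$.

\emph{Step 1: comparison of cells.} Let $g$ act by the adjoint representation, so that the curvature in $Q'$ is $gF$. We claim that, on compact parts of $Q\cap Q'$,
\begin{equation}\label{eCompare}
\mu\|u_{Q'}-gu_Q\|_2+\|\nabla u_{Q'}-g\nabla u_Q\|_2\la\mathsf e .
\end{equation}
By \eqref{eRemoveS}, the first bound follows from $\|[T_\lambda,g]U\|_2\la\mathsf e$. For the part $g_{\ll\mu}$, the commutator is at most $C\mu^{-1}\|\p_tg_{\ll\mu}\|_{2,\infty}\|U_{\gtrsim\mu}\|_{\infty,2}$. For the part $g_{\gtrsim\mu}$, each product is at most
\[
\|g_{\gtrsim\mu}\|_{2,\infty}\|U_{\gtrsim\mu}\|_{\infty,2}+\|g_{\gtrsim\mu}\|_{\infty,2}\|U_{\ll\mu}\|_{2,\infty}.
\]
All of these are $\la\mathsf e$, by lemma \ref{lWaves}(a). Next, $u_{Q'}-g_{\le\mu}u_Q$ is $\la\mathsf e/\mu$ in $L^2$, and $\la\mu^j\mathsf e$ in $H^j$ for every $j$. By interpolation it is $\la\mathsf e$ in $H^1$. The terms $(\nabla g_{\le\mu})u_Q$ and $g_{>\mu}\nabla u_Q$ are also $\la\mathsf e$. This proves \eqref{eCompare}.

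\emph{Step 2: the source term.} We use lemma \ref{lTrap} for $u=u_Q$, with the Levi-Civita connection, and with a function $\psi$ for which $\tilde\psi\lesssim1$. Let $\mathsf M=w_Q^{-1}\eta_Q(\nabla_X+y)$. We claim that
\begin{equation}\label{eSource}
\Big|\int\ip{\Box u}{\mathsf Mu}\,dv\Big|\la n^2\mu^{-2\beta-\delta/2}.
\end{equation}
By the definition of $y$, we have $\mathsf Mu\,dv=(m\p_x+\frac12m_x+O(k))u\,dz$, where $m$ is $k$ times a cutoff. We may ignore the integral of any product of a good term with a term of size $\mathsf e$. By \eqref{eSquare}, what remains of the integral is $\int\ip{\Dir_0u}{(2\p_t-\Dir_0)\mathsf Mu}dv$. The term $[\Dir_0,\mathsf M]u$ is good, and $\int\ip{\Dir_0u}{\mathsf M\Dir_0u}dv\la\mathsf e^2$ after an integration by parts. We are left with
\[
\int\ip{\Dir_0u}{(m\p_x\p_t+\p_x\p_tm)u}\,dz .
\]
The second factor is $\mu$ times a good term. By \eqref{eRemoveS}, the first is $-\mu^{-1}P\cN(A)U$ on the support of $m$, up to an error $\la\mathsf e/\mu$. Finally, $\mu^{-2}P(m\p_x\p_t+\p_x\p_tm)P$ differs from $m\cK+\cK m$ by $\pm\mu^{-2}[[m,P],P\p_x\p_t]$. This double commutator has norm $O(\mu^{-2})$, is localized at frequency $\mu$, and contributes $\la\mathsf e^2$. Now lemma \ref{lCubic} gives \eqref{eSource}.

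\emph{Step 3: summation.} Fix a large dyadic $\mu_0$. For each $\lambda$, choose $\psi$ so that $\psi=1$ on the cells with $\lambda\ell_Q\gtrsim\mu_0$, and so that $\lambda\ell_Q\gtrsim\mu_0$, with a smaller constant, on its support. Since $\ell_Q\sim r$, we can take either $\psi\equiv1$ or an increasing cutoff at $x\sim\mu_0/\lambda$.

Multiply the inequality in lemma \ref{lTrap} by $\eta_Q$, integrate, and sum over $Q$. All the sums converge absolutely, because $\sum w_Qn_Q^2<\infty$. This is where the absence of radiation is used. Since $\sum_Qd\eta_Q=0$, the divergence terms sum to
\[
-\sum_{Q,Q'}\int\eta_{Q'}\,d\eta_Q\big(J[u_Q]-J[u_{Q'}]\big)\,dv .
\]
The current is a pointwise quadratic form in $(u,\nabla u)$, and is unchanged when $g$ is applied to both. Its terms of top order carry a factor $k$. So, by \eqref{eCompare}, each summand is $\la w_Q(\mathsf e\,n\mu^{-\beta}+\mathsf e^2)$. The term with $|u|^2$ in lemma \ref{lTrap} is $\la w_Q\mathsf e^2$. Hence, for every $\epsilon>0$,
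\[
\sum_{\lambda\ell_Q\sim\mu_0}w_Q\int\eta_Q\left(|\p_xu_Q|^2+k^2|\nabla u_Q|^2\right)dv\lesssim\sum_{\lambda\ell_Q\gtrsim\mu_0}w_Qn_Q^2\,(\lambda\ell_Q)^{-2\beta-\delta/2+\epsilon}.
\]
Now sum over $\lambda$. For each $Q$ the sum on the right is geometric.

By \eqref{eCompare}, the factor $\eta_Q$ on the left may be replaced by any cutoff in $B_1$. By \eqref{eOffCone} and \eqref{eRemoveS}, $F_{\mu_0}$ is recovered, up to an error $\la\mathsf e$, by applying multipliers of order zero to the functions $\p_tu_Q$ with $\lambda\ell_Q\sim\mu_0$. Renaming $\mu_0$ as $\mu$, we conclude that
\[
\sum_Qw_Q\left(\|(kF)_\mu\|_2^2+\mu^{-2}\|\p_xF_\mu\|_2^2\right)\la\mu^{-2\beta-\delta/2},
\]
uniformly in $t_0$ and $R$.

\emph{Step 4: conclusion.} By lemma \ref{lWaves}(c), the second estimate in \eqref{eStr}, and the Cauchy--Schwarz inequality, the same sum with $L^\infty L^2$ norms is $\la\mu^{-2\beta-\delta/4}$. Summing in $\mu$ gives the first part of $\mathbf H(\beta')$ for every $\beta'<\beta+\delta/8$. On a time slice, the identity $\int|v|^2dx=-2\int x\ip v{\p_xv}dx$, with $x$ measured from the photon sphere, gives
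\[
\|F_\mu\|_{L^2}^2\lesssim\|kF_\mu\|_{L^2}^2+\|kF_\mu\|_{L^2}\|\p_xF_\mu\|_{L^2}.
\]
So $F_\mu$ obeys the corresponding bound with exponent $\beta'-\frac12$. This gives the second part of $\mathbf H(\beta+\delta/10)$ when its index $s$ is positive. Otherwise that part is contained in $\mathbf H(0)$.
\end{proof}

Thus $\mathbf H(\beta)$ holds for all $\beta$ and all $q$. By lemma \ref{lWaves}(a), the potentials and transition functions are smooth, uniformly in $Q$. So $A$ is a smooth connection on a smooth bundle. Let $\cE$ be the class of smooth tensors with
\[
\|r^jD^ju\|_{(q)}<\infty\qquad\text{for all $j$ and all }0<q<1 .
\]
We have proved that $F\in\cE$. By Sobolev's inequality in a cell, every $u\in\cE$ satisfies
\begin{equation}\label{ePointwise}
|r^jD^ju|\lesssim r^{-2}\varpi^{q/2}\qquad\text{for all }q<1 .
\end{equation}

\subsection{Strong convergence}\label{ssStrong}

Along a further subsequence, $(T[F_n]-T[F])dv$ converges weakly to a tensor-valued measure $\Theta$. It is divergence-free, and $|\Theta|\lesssim\mathfrak m$. In a cell it is also the limit of $T[F_n-F]dv$. By \eqref{eLfive}, $\Dir_0(F_n-F)$ is locally bounded in $L^{10/7}$, and so is precompact in $H^{-1}_{\rm loc}$. The localization principle for microlocal defect measures \cite{Ge} states that the defect measure of $F_n-F$ is then concentrated on the pairs $(\zeta,u)$ with $\gamma^a\zeta_au=0$. For such a $2$-form $u\ne0$, the covector $\zeta$ is null and $T[u]$ is a positive multiple of $\zeta\otimes\zeta$. So $\Theta$ is trace-free and positive semi-definite.

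Test ${\rm div}\,\Theta=0$ with $f\p_x$, which is allowed by \eqref{eMeasure}. This gives
\[
\int f_x\Theta_{11}+\kappa f(\Theta_{22}+\Theta_{33})-f_t\Theta_{01}=0 .
\]
By \eqref{eWeights}, $|f_t\Theta_{01}|\lesssim K^{-1}w(k^2\Theta_{00}+\Theta_{11})$. Hence $k^2\Theta_{00}=0$, and $F_n\to F$ strongly in $L^2_{\rm loc}$ away from $r=3$.

\section{Analyticity in the angular variables}\label{sAnalytic}

Near the horizon the rotations are long in the optical metric, so we must first show that the angular derivatives of $F$ lie in $\cE$. In this section, integrations by parts over the whole exterior are justified with the cutoffs $\chi(t/N)\chi(x/N)$, whose derivatives are $O(1/r)$.

\begin{lemma}\label{lHorizon}
If $u$ is a smooth $2$-form with $\|u\|_{(q)}<\infty$, then $\|u\|_{(q)}\lesssim\|r\Dir u\|_{(q)}+\|u1_{x\ge-2}\|_{(q)}$.
\end{lemma}

\begin{proof}
Identities \eqref{ePlus} and \eqref{eMinus} hold for $u$, with errors $O(|p|\int|u||\Dir u|V^{-1}d\omega)$. Take $p=\chi(x)V^{-q}h$, with $\chi=1$ for $x\le-2$ and $\chi=0$ for $x\ge-1$. For $x\le-2$, the quantities $\Lb p$, $V^{-1}L(Vp)$, $-Lp$ and $-V^{-1}\Lb(Vp)$ are all comparable to $w$. Subtract the identities and integrate.
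\end{proof}

Let $S_I=\Dir\Lie^IF$ and $|I|=j$. By \eqref{eCommute}, $S_I$ is a sum of terms
\begin{equation}\label{eSI}
-\cN(\Lie^{I'}i_\Omega F)\,\Lie^{I''}F,\qquad|I'|+|I''|=j-1,
\end{equation}
of which $\binom j{l+1}$ have $|I'|=l$. Since $[\Omega_i,\Omega_{i'}]$ is zero or $\pm$ one of the rotations, $\Lie^{I'}i_\Omega F$ is a sum of terms $\pm i_\Omega\Lie^{I'''}F$, at most $\binom l{l'}$ of which have $|I'''|=l'$.

\begin{lemma}\label{lAngular}
$\Lie^IF\in\cE$ for every word $I$.
\end{lemma}

\begin{proof}
On $x\ge-3$ this follows from $F\in\cE$, because $|\Omega_i|\lesssim r$ there. Suppose that it holds for words shorter than $I$, and write $u=\Lie^IF=\Lie_iu'$. By \eqref{ePointwise}, the factors $ri_\Omega\Lie^{I'''}F$ in \eqref{eSI} are $O(\varpi^{-\epsilon})$ for every $\epsilon>0$, as are their derivatives under $rD$. So $rS_I\in\cE$, and $r\Lie_i\Dir u'\in\cE$ by \eqref{eCommute}.

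Let $\tau_\sigma=e^{\sigma\Lie_i}$ be the rotation, lifted by parallel transport. It preserves each $\|\cdot\|_{(q)}$. By \eqref{eCommute}, $\tau_{-\sigma}\Dir\tau_\sigma-\Dir$ is multiplication by a matrix of size $O(|\sigma|r^{-1}\varpi^{-\epsilon})$. Hence $\|r\Dir(\tau_\sigma u'-u')\|_{(q)}\lesssim|\sigma|$. Apply lemma \ref{lHorizon} to $\tau_\sigma u'-u'$, divide by $\sigma$, and let $\sigma\to0$. This gives $\|u\|_{(q)}<\infty$ for all $q<1$.

We also know that $\varpi^{1/2}u\in\cE$. On a cell, $\|u\|_{H^j}\lesssim\|u\|_2^{1-j/N}\|u\|_{H^N}^{j/N}$. Taking $N$ large and using H\"older's inequality over the cells gives $u\in\cE$.
\end{proof}

Sobolev's inequality on the spheres, applied to these bounds, improves \eqref{ePointwise} to
\begin{equation}\label{ePointwiseTwo}
|r^jD^j\Lie^IF|\lesssim_{j,I}r^{-2}\varpi^{3/4}.
\end{equation}
From now on $q=1/2$ and $\|\cdot\|=\|\cdot\|_{(1/2)}$. Define
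\[
[u]=\|u\|+\|rD_xu\|+\|rkDu\|,\qquad|u|_*=\sup_{t,x}\,r^2\varpi^{-3/4}\|u(t,x,\cdot)\|_{L^2(d\omega)} .
\]
The next estimate has the same degenerate norm on both sides. This is why trapping costs no derivatives.

\begin{lemma}\label{lLossless}
If $u\in\cE$ is a $2$-form, then $[u]+|u|_*\lesssim[r\Dir u]+\|ku1_{x\ge-3}\|$.
\end{lemma}

\begin{proof}
Let $S=\Dir u$. Use lemma \ref{lTrap} with $\psi=\varrho^2$ and the full connection $D$, whose curvature is $O(r^{-2})$. By \eqref{eSquare}, $\Box u=-(2D_t-\Dir)S+O(r^{-2})u$. We have $|X|\lesssim r^3|k|w$ and $|y|\lesssim r^2w$. The curvature term contributes $O(\|u\|[u])$. The pairing of $DS$ with $D_Xu$ is $O([rS][u])$. So is its pairing with $yu$, away from $x=0$.

Near $x=0$ we must estimate terms $\int\chi y\ip{\gamma^aD_aS}u\,dv$, with $\chi$ a cutoff in $x$. Insert $1=\p_xx$ and integrate by parts in $x$. When the derivative does not fall on $D_aS$, the result is $O(\|rk\,D(rS)\|+\|rS\|)[u]$. When it does, commute $D_x$ with $D_a$, and integrate by parts in the direction $e_a$. The new term is bounded by $\|rD_x(rS)\|(\|rkDu\|+\|u\|)$, and the commutator is bounded like the earlier terms. Therefore $[u]\lesssim[rS]+\|u\|$.

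Now apply lemma \ref{lHorizon}, and the inequality $\|u1_{x\ge-2}\|\le\epsilon\|rD_xu\|+C_\epsilon\|ku1_{x\ge-3}\|$. This proves the bound for $[u]$.

For $|u|_*$, note that $\Dir D_xu=D_xS+O(\kappa)Du+O(r^{-2})u$. So the local energy inequality in a box bounds $u$ and $rD_xu$ in $L^2$ on each time slice in terms of $[u]+[rS]$. Sobolev's inequality in $x$ finishes the proof; the weight in $|u|_*$ is the one given by $w\,dv$ on a box.
\end{proof}

\begin{lemma}\label{lAnalytic}
There is $\theta>0$ such that
\[
\sum_{j\ge0}\frac{\theta^j}{j!}\max_{|I|=j}\ \sup\,r^2\varpi^{-3/4}|\Lie^IF|<\infty .
\]
\end{lemma}

\begin{proof}
Put $\tn u=\sum_{|J|\le2}([\Lie^Ju]+|\Lie^Ju|_*)$ and $a_j=\max_{|I|=j}\tn{\Lie^IF}$. These numbers are finite, by lemma \ref{lAngular}. We claim that
\begin{equation}\label{eAlgebra}
\sum_{|J|\le2}\big[\Lie^J\big(r\cN(i_\Omega v)u\big)\big]\lesssim\tn v\,\tn u .
\end{equation}
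Indeed, the covariant space $H^2(S^2)$ is an algebra, by Kato's inequality and Sobolev's inequality. In each term, estimate a factor which carries no derivative $D$ by $|\cdot|_*$, and the other by $[\cdot]$. The weights are acceptable because $r|\Omega|\,r^{-2}\varpi^{3/4}\lesssim1$. The commutators of $\Lie^J$ with $D$ are bounded by \eqref{ePointwiseTwo}.

Apply lemma \ref{lLossless} to $u=\Lie^J\Lie^IF$, with $|J|\le2$ and $|I|=j\ge1$. Writing $u=\Lie_iu'$, we have $\|ku1_{x\ge-3}\|\lesssim[u']\le a_{j-1}$. Also, $\Dir u-\Lie^JS_I$ contains at most $j+1$ derivatives of the factor $F$ on which $\Lie^I$ acts, with coefficients controlled by \eqref{ePointwiseTwo}. It too contributes $O(a_{j-1})$. So \eqref{eSI} and \eqref{eAlgebra} give
\[
a_j\le Ca_{j-1}+C\sum_{l=0}^{j-1}\binom j{l+1}\Big(\sum_{l'\le l}\binom l{l'}a_{l'}\Big)a_{j-1-l},
\]
with $C$ independent of $j$. The sums $\Sigma_N=\sum_{j\le N}a_j\theta^j/j!$ therefore satisfy
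\[
\Sigma_N\le a_0+C\theta\left(\Sigma_{N-1}+e^\theta\Sigma_{N-1}^2\right).
\]
For small $\theta$, induction gives $\Sigma_N\le2a_0$ for all $N$. Sobolev's inequality on the spheres gives the lemma.
\end{proof}

\section{Stationarity of the limit}\label{sStationary}

We regard the null components of $F$ as tensors on the unit sphere, measured with $g_{S^2}$. Let $\phi_+$ and $\phi_-$ be the restrictions of $i_LF$ and $i_{\Lb}F$ to the spheres. Let $\phi_0=(\rho,\sigma)$, where $\rho=V^{-1}F(\p_t,\p_x)$ and $\sigma$ is the angular component of $F$ divided by the area form of $S^2$. We write $\sD$ for any linear combination of the covariant gradient, divergence and curl on $S^2$ and their Hodge duals, and $*$ for any invariant bilinear product. Equations \eqref{eYM} take the form
\begin{equation}\label{eNull}
D_{\Lb}\phi_+=V\sD\phi_0,\qquad D_L\phi_-=V\sD\phi_0,\qquad D_t\phi_0=\sD\phi_\pm,\qquad D_x\phi_0=\sD\phi_\pm,
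\end{equation}
where both signs occur on the right of the last two equations.

Fix $x_1$, and work in $x\le x_1$. There $V\sim\varpi$, and $V(x')\lesssim V(x)$ for $x'\le x$. For a tensor on the spheres, put
\[
|u|_\theta(x)=\sum_j\frac{\theta^j}{j!}\max_{|I|=j}\ \sup_{t,\omega}|\Lie^Iu| .
\]
The Leibniz rule gives $|u*v|_\theta\lesssim|u|_\theta|v|_\theta$. Since $\sum\Omega_i\otimes\Omega_i$ is the inverse metric on $S^2$, we also have $|\sD u|_{\theta'}\lesssim(\theta-\theta')^{-1}|u|_\theta$ for $\theta'<\theta$. By lemma \ref{lAnalytic}, $|\phi_\pm|_\theta\lesssim V^{1/4}$ and $|\phi_0|_\theta\lesssim V^{-1/4}$.

We need a transport estimate. Let $Y$ be $\p_x$, $L$ or $\Lb$. The commutator of $\Lie^I$ with $D_Y$ is a sum like \eqref{eSI}, with $F(\Omega,Y)$ in place of $i_\Omega F$. Its norm is therefore $O(|\phi_\pm|_\theta|u|_\theta)$, and $|\phi_\pm|_\theta$ is integrable on $(-\infty,x_1]$. Gr\"onwall's inequality, applied to the partial sums of the series, gives
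\begin{equation}\label{eTransport}
|u|_\theta(x)\lesssim|u|_\theta(x_0)+\Big|\int_{x_0}^x|D_Yu|_\theta\,dx'\Big| .
\end{equation}
If each $\Lie^Iu$ tends to zero uniformly as $x\to-\infty$, we may take $x_0=-\infty$ and omit the first term.

Below we decrease $\theta$ finitely many times without comment. Integrating the last equation in \eqref{eNull} from $x_1$, and then the first two from $-\infty$, gives
\begin{equation}\label{eSharp}
|\phi_0|_\theta\lesssim1,\qquad|\phi_\pm|_\theta\lesssim V .
\end{equation}

Define $\Phi$ by $D_x\Phi=V\rho$ and $\Phi\to0$ as $x\to-\infty$. By \eqref{ePointwiseTwo}, this equation can be differentiated any number of times with $D_t$ and $\Lie_i$. So $\Phi$ is smooth, and these derivatives of $\Phi$ are $O(V^{3/4})$. By \eqref{eTransport}, $|\Phi|_\theta\lesssim V$. Put
\[
W=i_{\p_t}F-D\Phi,\qquad\dot F=DW=D_tF-[F,\Phi],
\]
where $DW$ is the covariant exterior derivative. Then $W(\p_x)=0$. We have $\Dir D_tF=-\cN(i_{\p_t}F)F$ and $\Dir[F,\Phi]=-\cN(D\Phi)F$, so
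\[
\Dir\dot F=-\cN(W)F .
\]
Let $W_t$ and $W_S$ be the time and angular parts of $W$, and mark the null components of $\dot F$ with a dot. We obtain the closed linear system
\begin{equation}\label{eLinear}
\begin{gathered}
D_xW_t=-V\dot\rho,\qquad D_xW_S=\tfrac12(\dot\phi_+-\dot\phi_-),\qquad D_x\dot\phi_0=\sD\dot\phi_\pm+W_S*\phi_\pm,\\
D_{\Lb}\dot\phi_+,\ D_L\dot\phi_-=V\sD\dot\phi_0+W_t*\phi_\pm+VW_S*\phi_0 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lVanish}
$W=0$.
\end{lemma}

\begin{proof}
We have $W_S=\frac12(\phi_++\phi_-)-\sD\Phi$ and, by \eqref{eNull}, $\dot\phi_0=\sD\phi_\pm-[\phi_0,\Phi]$. So $|W_S|_\theta+|\dot\phi_0|_\theta\lesssim V$. The quantities $W_t=-D_t\Phi$ and $\dot\phi_\pm=D_t\phi_\pm-[\phi_\pm,\Phi]$ tend to zero as $x\to-\infty$, with all their angular derivatives. So \eqref{eLinear} and \eqref{eTransport} give $|W_t|_\theta+|\dot\phi_\pm|_\theta\lesssim V^2$. Hence, for some $\theta_0>0$ and all $\theta\le\theta_0$,
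\[
\Psi_\theta=|W_S|_\theta+|\dot\phi_0|_\theta+V^{-1/2}\big(|W_t|_\theta+|\dot\phi_+|_\theta+|\dot\phi_-|_\theta\big)
\]
is bounded on $(-\infty,x_1]$.

Suppose that $x_0=-\infty$, or that $W$ vanishes for $x\le x_0$. By \eqref{eLinear}, \eqref{eTransport} and \eqref{eSharp},
\[
\Psi_{\theta'}(x)\le\frac C{\theta-\theta'}\int_{x_0}^xV^{1/2}\Psi_\theta\,dx'\qquad\text{for }\theta'<\theta\le\theta_0,\quad x_0<x\le x_1 .
\]
We iterate this $N$ times with steps $\theta_0/(2N)$, as in the abstract Cauchy--Kovalevskaya theorem \cite{Ni}. With $d=\int_{x_0}^xV^{1/2}dx'$,
\[
\Psi_{\theta_0/2}(x)\le\frac1{N!}\Big(\frac{2CNd}{\theta_0}\Big)^N\sup\Psi_{\theta_0}.
\]
The right side tends to zero if $d<\theta_0/(6C)$. Since $\int_{-\infty}^{x_1}V^{1/2}dx<\infty$, finitely many such steps show that $W=0$ for $x\le x_1$. Finally, $x_1$ was arbitrary.
\end{proof}

\begin{proof}[Proof of theorem \ref{tMain}]
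The limit was constructed in section \ref{ssLimit}. It is smooth by lemma \ref{lInduction}, and the strong convergence was proved in section \ref{ssStrong}. Lemma \ref{lVanish} says that $i_{\p_t}F=D\Phi$. The energy of the limit is independent of $t$, and is at most $E$ by weak lower semicontinuity on a time slab. Consider the frame consisting of $L$, $\varpi^{-1}\Lb$ and angular vectors of unit length in the Schwarzschild metric. The components of $F$ in this frame are $O(r^{-2})$, by \eqref{eSharp} near the horizon and by \eqref{ePointwise} elsewhere.
\end{proof}

\begin{proof}[Proof of corollary \ref{cPeriodic}]
Let $t_n$ be the multiples of the period, so that each $A_n$ is gauge equivalent to the given solution. The gauge transformations from that solution to the gauges of section \ref{ssLimit} are locally bounded in $W^{1,5}$, and a subsequence converges. Their limit is a gauge equivalence with $A_\infty$. It is smooth, because both connections are.
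\end{proof}

\appendix

\section{Analysis of the null form}\label{sTrilinear}

We prove lemma \ref{lTrilinear}. Normalize $c_i=1$. The bound $\Lambda_0$ follows by placing the factor of lowest frequency in $L^2L^\infty$, one of the others in $L^\infty L^2$, and the third in $L^2$. For the other bound, expand in a basis of the Lie algebra. We must then estimate $\int\ip{\gamma(i_Yv_1)v_2}{v_3}dz$ for real forms, where $\gamma(a)=\gamma^ba_b$. We suppress factors $\Lambda^\epsilon$.

\emph{Reduction to Minkowski space.} Let $\ell=\Lambda^{-1/3}$, and take a partition of unity $\sum\chi_\alpha^3=1$ adapted to space-time cubes of side $\ell$. In each cube use spatial normal coordinates and a radially parallel frame. Then $\Dir_0=\Dir_\flat+O(\ell^2)\p+O(1)$, where $\Dir_\flat=\gamma^a\p_a$, and the derivatives of the $O(\ell^2)$ coefficients are $O(\ell)$. Put
\[
\|v\|_X=\ell^{-1/2}\|v\|_2+\ell^{1/2}\|\Dir_\flat v\|_2,\qquad\|v\|_{X'}=\|v\|_X+\Lambda^{-1}\|\p v\|_X .
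\]
Since $\ell^2\Lambda=\ell^{-1}$, the cubes in a time slab $I$ of length $\sim\ell$ satisfy
\[
\Big(\sum_\alpha\|\chi_\alpha v_i\|_{X'}^2\Big)^{1/2}\lesssim m_{i,I}:=1+\ell^{1/2}\sum_{j\le1}\Lambda^{-j}\|\p^j\Dir_0v_i\|_{L^2(I)L^2}.
\]
For every wave, $\sum_Im_{i,I}^2\lesssim\ell^{-1}+\ell\Lambda^{2/3}=2\ell^{-1}$. For the pure one, $m_{i,I}\lesssim1$. Hence $\sum_Im_{1,I}m_{2,I}m_{3,I}\lesssim\Lambda^{1/3}$. Smooth scalar factors can be absorbed in $v_1$. Since $\frac13+\frac9{14}=1-\frac1{42}$, it suffices to prove on $\R^{1+3}$, for constant $Y$, that
\begin{equation}\label{eFlat}
\Big|\int\ip{\gamma(i_Yv_1)v_2}{v_3}\,dz\Big|\lesssim\Lambda^{9/14}\prod\|v_i\|_{X'} .
\end{equation}

\emph{Linear estimates.} Let $d(\zeta)=|\gamma(\zeta)\hat v(\zeta)|/|\hat v(\zeta)|$, so that $d\ge||\tau|-|\xi||$. By the Cauchy--Schwarz inequality, $\|d^{1/2}\hat v\|_2\lesssim\|v\|_X$. Let $v^\sharp$ have Fourier transform $|\hat v|$. Write $v^\sharp$ as a superposition of the free waves supported on $\tau=\pm|\xi|+m$, and use $\int(\ell^{-1}+\ell m^2)^{-1}dm=\pi$. Conservation of $L^2$ for free waves, and Strichartz's inequality \cite{Str} that a free wave in $\dot H^{1/2}(\R^3)$ lies in $L^4(\R^4)$, give
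\[
\|v\|_{\infty,2}\lesssim\|v\|_X,\qquad\|v\|_{L^4}+\|v^\sharp\|_{L^4}\lesssim\||\xi|^{1/2}v\|_X\lesssim\Lambda^{1/2}\|v\|_{X'} .
\]

Let $\nu=\Lambda^{5/7}$, and split each factor at $|\zeta|=\nu$. A low-frequency factor is $O(\nu^{5/4})$ in $L^4L^\infty$, by Bernstein's inequality. The other two factors are $O(\ell^{3/8})$ in $L^{8/3}L^2$, by interpolation. So all terms with a low-frequency factor contribute $O(\nu^{5/4}\ell^{3/4})=O(\Lambda^{9/14})$ to \eqref{eFlat}.

\emph{The symbol.} Suppose that $\zeta_1+\zeta_2+\zeta_3=0$ and $|\zeta_i|\ge\nu$. Put $w_i=\hat v_i(\zeta_i)$ and $d=\max d_i(\zeta_i)$. We claim that
\begin{equation}\label{eSymbol}
|\ip{\gamma(i_Yw_1)w_2}{w_3}|\lesssim(d/\nu)^{1/2}|w_1||w_2||w_3|,
\end{equation}
where the pairing is extended complex-bilinearly. We may assume that $d\ll\nu$. Then $|\tau_i|\sim|\zeta_i|$, and the vectors $n_i=\xi_i/\tau_i$ satisfy $|n_i|^2=1+O(d/|\tau_i|)$. From $\sum\tau_i=0$ and $\sum\tau_in_i=0$ we get
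\[
-\frac{\tau_1\tau_3}{\tau_2}|n_1-n_3|^2=\sum_i\tau_i|n_i|^2=O(d).
\]
Since $|\tau_2|\le|\tau_1|+|\tau_3|$, this gives $|n_1-n_3|^2\lesssim d/\nu$. The same holds for the other pairs. So there is one unit vector $n$ such that
\[
|(1+\gamma\cdot n)w_i|\lesssim(d/\nu)^{1/2}|w_i|\qquad\text{for }i=1,2,3 .
\]
The relation $2n^j=\gamma^j(\gamma\cdot n)+(\gamma\cdot n)\gamma^j$ now gives $\ip{\gamma^jw_2}{w_3}=-n^j\ip{w_2}{w_3}$, up to an error allowed by \eqref{eSymbol}. Up to such an error, the left side of \eqref{eSymbol} is therefore
\[
|w_1(Y,e_0-n)|\,|\ip{w_2}{w_3}| .
\]
Because $w_1$ is a $2$-form, its contraction with $e_0-n$ is, up to sign, the $1$-form part of $c(e^0+n_je^j)w_1$. The norm of that form is $|(1+\gamma\cdot n)w_1|$. This proves \eqref{eSymbol}.

Finally, apply Plancherel's theorem. Place the factor with the largest $d_i$ in $L^2$, with the weight $d_i^{1/2}$, and the other two in $L^4$. The high frequencies contribute $O(\nu^{-1/2}\Lambda)=O(\Lambda^{9/14})$. This proves \eqref{eFlat} and the lemma. \qed

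\end{document}
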